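\documentclass[11pt, a4paper]{amsart}
\usepackage{times}
\usepackage{a4wide}
\usepackage{enumerate}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\mat}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4 \end{smallmatrix}\right)}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cC}{\mathcal{C}}
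\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Icosahedral fields, ramified primes and forms of weight one]{Icosahedral fields, ramified primes and modular forms of weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of automorphic icosahedral representations in terms of the product of the ramified primes, rather than the conductor, and uniformly in the base field. We deduce the expected optimal estimate $\dim S_1(N,\chi)\ll N^{1/2+\eps}$ for every powerful level~$N$ and every character~$\chi$. We also deduce that $O(X^{13/14+\eps})$ quintic $A_5$-fields of discriminant at most~$X$ are not totally real, and we obtain a power saving in the discriminant for the number of totally imaginary $A_5$-extensions of a totally real field that are unramified at all finite places.
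\end{abstract}

\maketitle

\section{Introduction}

In \cite{Serre}, Serre expresses the dimension of the space $S_1(N,\chi)$ of cusp forms of weight one, for a prime level~$N$ and the quadratic character~$\chi$, through a class number and the numbers of certain quartic and quintic fields.

Behind this lies the theorem of Deligne and Serre~\cite{DS}, which attaches a two-dimensional Artin representation to every newform of weight one. Its projective image is dihedral or one of $A_4$, $S_4$ and $A_5$. In the last three cases the form is called {\em exotic}. The dihedral forms contribute $O(N^{1/2+\eps})$ to the dimension. Exotic forms appear to be rare, and so one expects
\begin{equation}\label{eq:conj}
\dim S_1(N,\chi)\ll_\eps N^{1/2+\eps}
\end{equation}
for all $N$ and~$\chi$. We recall what is known.

\subsection*{Prime level}
Duke~\cite{Duke} obtained the exponent $11/12$ in Serre's setting. His idea was that the Hecke eigenvalues of exotic forms satisfy linear relations, which a large sieve inequality can detect. For the solvable types, class field theory gives more, as in the work of Ellenberg~\cite{Ell}, Kl\"uners~\cite{Klu} and Bhargava and Ghate~\cite{BG}. It does not apply to the icosahedral type.

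\subsection*{General level}
Wong~\cite{Wong} extended Duke's method to all levels. Michel and Venkatesh~\cite{MV} replaced the large sieve by Kuznetsov's formula and proved $\dim S_1(N,\chi)\ll N^{6/7+\eps}$, together with an analogue over any fixed number field. To our knowledge this is still the best exponent, also when $N$ is assumed to be a square.

\subsection*{Quintic fields}
Malle's conjecture~\cite{Malle} predicts $X^{1/2+o(1)}$ quintic fields of discriminant at most~$X$ whose Galois closure has group~$A_5$. The upper bounds we know of rest on the parametrisation of quintic rings. They are $o(X)$ by Bhargava~\cite{Bha}, $O(X^{399/400+\eps})$ by Shankar and Tsimerman~\cite{ST}, and $O(X^{39/40+\eps})$ by Bhargava, Cojocaru and Thorne~\cite{BCT}.

If such a field is not totally real, then it comes from a form of weight one, by the work of Khare, Wintenberger and Kisin~\cite{KW,Kisin}. Nevertheless the bound of~\cite{MV} gives nothing here. A prime $p$ at which the form is supercuspidal contributes at least $p^2$ to the level of every twist. The level can thus be as large as the discriminant, and summing over square discriminants only yields $X^{1/2+6/7+\eps}$.

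\subsection*{Ramified primes}
In this article, we show that every ramified prime $p$ need only be counted once. We also make the dependence on the base field explicit.

Let $F$ be a number field of degree~$n$, with absolute Galois group $G_F$ and with discriminant of absolute value~$D$. An {\em exotic representation} is a continuous homomorphism $r:G_F\to\PGL_2(\CC)$ with image isomorphic to $A_4$, $S_4$ or $A_5$, taken up to conjugacy. By a theorem of Tate (see \cite[\S6]{Serre}), it lifts to an Artin representation $\rho:G_F\to\GL_2(\CC)$, which is unique up to twist. We call $r$ {\em automorphic} if there is a cuspidal representation $\pi$ of $\GL_2(\AAA_F)$ that corresponds to $\rho$ at every place.\footnote{It is enough to ask this at almost every place, see \cite[\S12]{JL} and~\cite{MR}.}

\begin{theorem}\label{thm:main}
Let $\fq$ be a squarefree ideal of~$F$ of norm~$q$. Let $e(F,\fq)$ be the number of automorphic exotic representations of $G_F$ that are unramified at all finite places not dividing~$\fq$. For every $\eps>0$ we have
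\begin{enumerate}[(a)]
\item\label{main:a} $e(F,\fq)\ll_{F,\eps} q^{6/7+\eps}$,
\item\label{main:b} $e(F,\fq)\ll_{n,\eps} D^{1/2}(Dq)^{1-\frac{1}{6n+1}+\eps}$.
\end{enumerate}
\end{theorem}

For comparison, the theorem of~\cite{MV} gives the exponent $12/7$ in~\eqref{main:a} for $F=\QQ$. We use Duke's linear relations and follow the strategy of Michel and Venkatesh, with two changes. First, we work on $\SL_2$, so that neither the lift $\rho$ nor its central character has to be controlled. Secondly, at a ramified prime we take as test function the Bessel function of a representation of $\GL_2$ over the residue field, and not a new vector. The resulting family has size about $D^{3/2}q$, and its Kloosterman sums are as small as those of squarefree level~$\fq$. Kuznetsov formulas with prescribed local components have been developed for $\PGL_2$ over~$\QQ$ by Hu, Petrow and Young~\cite{HPY}. We only need an inequality, which we prove directly.

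\medskip
The theorem bears on three questions:
\begin{enumerate}[(1)]
\item\label{q:1} For which levels does the estimate \eqref{eq:conj} hold?
\item\label{q:2} How many quintic $A_5$-fields are there?
\item\label{q:3} How many unramified $A_5$-extensions can a number field have?
\end{enumerate}

For the first question, write $\mathrm{rad}(N)$ for the product of the primes dividing~$N$. Recall that $N$ is {\em powerful} if $\mathrm{rad}(N)^2$ divides~$N$.

\begin{corollary}\label{cor:dim}
For every $N$ and every Dirichlet character $\chi$ modulo~$N$, we have
\[ \dim S_1(N,\chi)\ll_\eps N^{\eps}\big(N^{1/2}+\mathrm{rad}(N)^{6/7}\big).\]
In particular, the estimate \eqref{eq:conj} holds whenever $\mathrm{rad}(N)\le N^{7/12}$, and hence for all powerful~$N$.
\end{corollary}

The exponent $1/2$ cannot be lowered for powerful levels.\footnote{The order of discriminant $-3^{2k+1}$ has class number $3^{k-1}$, and its ring class characters give $\gg N^{1/2}$ independent cusp forms of level $N=3^{2k+1}$ with the same character.} For such levels the proof shows that exotic forms contribute only $O(N^{3/7+\eps})$.

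On the second question, we obtain the following result.

\begin{corollary}\label{cor:fields}
The number of quintic $A_5$-fields that are not totally real and have discriminant at most $X$ is $O_\eps(X^{13/14+\eps})$. At most $O_\eps(\Delta^{3/7+\eps})$ of them have a given discriminant~$\Delta$.

More generally, let $F$ be a fixed totally real field. The same bounds hold for the quintic extensions of $F$ whose Galois closure over $F$ is totally imaginary with group~$A_5$, in terms of the norm of the relative discriminant.
\end{corollary}

For the third question, the volume of the Hilbert modular variety gives the trivial exponent~$3/2$. We improve on it by a power.

\begin{corollary}\label{cor:unram}
A totally real field of degree $n$ and discriminant $D$ has $O_{n,\eps}(D^{\frac32-\frac1{6n+1}+\eps})$ totally imaginary $A_5$-extensions that are unramified at all finite places.
\end{corollary}

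Finally, let us say what is not proved here. For squarefree~$N$, Corollary~\ref{cor:dim} is just the bound of~\cite{MV}, so the estimate \eqref{eq:conj} remains open in general. Corollary~\ref{cor:fields} is far from Malle's exponent, and it leaves out the totally real fields. By a theorem of Booker~\cite{Booker}, Artin's holomorphy conjecture implies that all exotic representations of $G_\QQ$ are automorphic. Under that conjecture, the first part of Corollary~\ref{cor:fields} therefore holds for all quintic $A_5$-fields. Proofs of the conjecture have recently been claimed, see~\cite{AH}. We make no use of them.

\section{Certain local test functions and orbital integrals}\label{sec:local}

Let $k$ be a local field of characteristic zero, $|\cdot|$ its normalised absolute value and $\psi$ a non-trivial additive character. Put $G=\SL_2(k)$ and
\[ n(x)=\mat 1x01,\qquad U=\{n(x) \;|\; x\in k\},\qquad w_c=\mat 0{-1/c}c0.\]
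If $k$ is non-Archimedean, we write $\cO$, $\fp=(\varpi)$ and $\FF$ for its ring of integers, maximal ideal and residue field, and we let $\ell=\#\FF$ and $K=\SL_2(\cO)$. We then give $\cO$ and $K$ volume one. If $k$ is Archimedean, we fix Haar measures once and for all. In both cases $U\backslash G$ carries the quotient measure.

Let $\cC(\psi)$ be the space of smooth functions $f$ on $G$ that are compactly supported modulo~$U$ and satisfy $f(n(x)g)=\psi(x)f(g)$. For $f,f'\in\cC(\psi)$ and $c\in k^\times$, define
\[ (f,f')=\int_{U\backslash G} f(g)\overline{f'(g)}\,dg,\qquad I(c;f,f')=\int_G f(w_cg)\overline{f'(g)}\,dg.\]
The first pairing also makes sense when $f$ is a $\psi$-Whittaker function of a representation of $\GL_2(k)$. Twisting the representation does not change the restrictions of its Whittaker functions to~$G$.

We begin with a trivial estimate.

\begin{lemma}\label{lem:trivial}
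For $f\in\cC(\psi)$ there is a constant $C$ such that $I(c;f,f)=0$ for $|c|>C$ and $|I(c;f,f)|\le C|c|^{-1}$ for all~$c$.
\end{lemma}

\begin{proof}
The bottom row identifies $U\backslash G$ with $k^2\setminus\{0\}$. Let $\Omega$ be the compact subset corresponding to the support of~$f$. If $g$ has rows $u_1,u_2$, then $w_cg$ has bottom row $cu_1$. So the integrand vanishes unless $cu_1$ and $u_2$ both lie in~$\Omega$. Their determinant is~$c$, which is therefore bounded. Replacing $g$ by $n(x)g$ adds $cxu_2$ to $cu_1$. Hence, for fixed $u_2\in\Omega$, the variable $x$ is confined to a set of measure $O(|c|^{-1})$.
\end{proof}

For the rest of this section, $k$ is non-Archimedean of residue characteristic $p>5$.

Suppose first that $\psi$ is trivial on $\cO$ but not on $\fp^{-1}$. For $j\ge0$, let $t_j=\diag(\varpi^j,\varpi^{-j})$. Let $f_j\in\cC(\psi)$ be supported on $Ut_jK$, with $f_j(n(x)t_j\kappa)=\ell^{-j}\psi(x)$ for $\kappa\in K$.

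\begin{lemma}\label{lem:unram}
\begin{enumerate}[(a)]
\item The functions $f_j$ are orthonormal.
\item Let $W$ be the spherical Whittaker function, with $W(1)=1$, of an unramified generic representation with Satake parameters $\alpha_1,\alpha_2$. Then $(W,f_j)=\sum_{m=-j}^{j}(\alpha_1/\alpha_2)^m$.
\item Put $c'=c\varpi^{i+j}$. Then $I(c;f_i,f_j)$ vanishes if $c'\notin\cO$ and equals $\ell^{-i-j}$ if $c'$ is a unit. If $c'\in\fp$, then
\[ |I(c;f_i,f_j)|\le 2\,\ell^{-i-j}\,|c'|^{-1/2}\min(\ell^{2i},|c'|^{-1})^{1/2}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
The sets $U\backslash Ut_jK$ are disjoint and have volume $\ell^{2j}$. This gives~(a). It also gives~(b), in view of the usual formula $W(t_j)=\ell^{-j}\sum_{m=-j}^j(\alpha_1/\alpha_2)^m$.

For (c), we have $I(c;f_i,f_j)=\ell^{j}\int_k f_i(w_cn(x)t_j)\overline{\psi(x)}\,dx$. Write $x=d\varpi^{2j}/c'$. Then $w_cn(x)t_j$ lies in $Ut_iK$ exactly when $c'$ and $d$ generate the ideal~$\cO$. For $c'\in\cO$ we find
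\[ I(c;f_i,f_j)=\ell^{-i-j}\sum_{d\in(\cO/c')^\times}\psi\Big(-\frac{\varpi^{2i}d^{-1}+\varpi^{2j}d}{c'}\Big).\]
The claim is now Weil's bound for Kloosterman sums.
\end{proof}

We turn to the ramified case. Let $r:G_k\to\PGL_2(\CC)$ be ramified, with image of order prime to~$p$. A lift $\rho$ with finite image is scalar on wild inertia. As $p$ is odd, we may twist it so that $\det\rho$ has order prime to~$p$, and then $\rho$ is tame. Its restriction to inertia is a sum of two distinct characters. The corresponding representation $\pi$ of $\GL_2(k)$ is thus either supercuspidal of depth zero, or a principal series attached to two tame characters that differ on~$\cO^\times$. In both cases, the vectors fixed by the kernel of $\GL_2(\cO)\to\GL_2(\FF)$ form an irreducible representation $\sigma$ of $\GL_2(\FF)$. Its dimension is $\ell-1$ or $\ell+1$, respectively (see~\cite{BH}).

\begin{proposition}\label{prop:ram}
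Let $\pi$ be as above, and suppose that $\psi$ is trivial on $\fp$ but not on~$\cO$. There are a $\psi$-Whittaker function $W$ of~$\pi$ and a function $f\in\cC(\psi)$ with the following properties, where all implied constants are absolute.
\begin{enumerate}[(a)]
\item $\int_{k^\times}|W(\diag(y,1))|^2\,dy/|y|=\ell^{-1}$.
\item $(f,f)\asymp1$ and $(W,f)\asymp\ell^{-1/2}$.
\item $I(c;f,f)=0$ for $c\notin\cO$, and $I(c;f,f)\ll\ell^{-1/2}|c|^{-1/2}$ for $c\in\cO$.
\end{enumerate}
\end{proposition}

\begin{proof}
We view $\psi$ as a non-trivial character of~$\FF$. Up to scalars, $\sigma$ contains a unique vector $\xi\neq0$ with $\sigma(n(x))\xi=\psi(x)\xi$ for $x\in\FF$. Let $W$ be its Whittaker function. The function $y\mapsto W(\diag(y,1))$ is non-zero, by the theory of the Kirillov model. On its support we have $\psi(xy)=\psi(x)$ for all $x\in\cO$, that is, $y\in1+\fp$. It is also invariant under $1+\fp$. After scaling it is therefore the characteristic function of $1+\fp$, which proves~(a).

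The restriction of the Whittaker functional to $\sigma$ is a multiple of $\langle\,\cdot\,,\xi\rangle$. Hence $W$ agrees on $K$ with the Bessel function
\[ J(\kappa)=\langle\sigma(\kappa)\xi,\xi\rangle/\langle\xi,\xi\rangle.\]
Let $W_0$ be equal to $W$ on $UK$ and to zero elsewhere on~$G$, and put $f=\ell^{1/2}W_0$.

The restriction of $\sigma$ to $\SL_2(\FF)$ is irreducible or a sum of two irreducible representations of equal dimension. By its uniqueness, $\xi$ lies in one constituent, whose dimension $m$ satisfies $m\asymp\ell$. Schur's orthogonality relations give $(f,f)=\ell/m$ and $(W,f)=\ell^{1/2}/m$, whence~(b). They also give
\[ I(c;f,f)=\frac{\ell}{m}\int_k W_0(w_cn(x))\overline{\psi(x)}\,dx.\]
The bottom row of $w_cn(x)$ is $(c,cx)$, so the integral vanishes for $c\notin\cO$.

Let $c$ be a unit. Then $x$ runs over $\cO$ and the integral equals
\[ J(w_c)=\frac1\ell\sum_{x\in\FF}\overline{\psi(x)}\,\tr\sigma(w_cn(x)).\]
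Let $E=\FF\times\FF$ if $\sigma$ is a principal series, and let $E$ be the quadratic extension of $\FF$ otherwise. Write $E^1$ for its group of elements of norm one. By the character table of $\GL_2(\FF)$, there are a sign and a character $\theta$ of $E^1$ such that $\sigma$ has trace $\pm\sum_{t\in E^1,\ \tr t=\tau}\theta(t)$ at every non-central element of $\SL_2(\FF)$ of trace~$\tau$. The element $w_cn(x)$ is non-central of trace~$cx$. Consequently,
\[ J(w_c)=\pm\frac1\ell\sum_{t\in E^1}\theta(t)\,\overline{\psi(c^{-1}\tr t)}.\]
The last sum is at most $2\ell^{1/2}$ in absolute value, by Weil's bound (see \cite[Sommes trig.]{SGA}). This is the required estimate.

Finally, let $c\in\fp$. Then $x=d/c$ with $d\in\cO^\times$, and
\[ w_cn(d/c)=n\big(-(cd)^{-1}\big)\mat{d^{-1}}0cd.\]
The last matrix reduces to $\diag(d^{-1},d)$, at which $J$ vanishes unless $d\equiv\pm1\bmod\fp$. The integral is therefore
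\[ |c|^{-1}\sum_{\pm}J(\pm1)\int_{1+\fp}\psi\Big(\mp\frac{d+d^{-1}}{c}\Big)\,dd.\]
The map $d\mapsto s=d^{1/2}-d^{-1/2}$ is a measure-preserving bijection from $1+\fp$ to~$\fp$, and $d+d^{-1}=2+s^2$. The Gauss integral $\int_\fp\psi(\mp s^2/c)\,ds$ has absolute value $\ell^{-1/2}|c|^{1/2}$. This completes the proof of~(c).
\end{proof}

\section{A large sieve inequality via Poincar\'e series}

From now on, implied constants depend only on $n$ and~$\eps$, unless we indicate otherwise. Note that $C^{\omega(\fq)}\ll q^\eps$ for every such constant~$C$, where $\omega$ counts prime divisors.

Let $S$ be the set of places of $F$ that are infinite or divide~$30$. Let $\fq$ be a squarefree ideal prime to~$30$, of norm~$q$, and let $T$ consist of $S$ and the primes dividing~$\fq$. By a {\em family of level~$\fq$} we mean a set $\cR$ of automorphic exotic representations such that
\begin{enumerate}[(i)]
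\item each member is unramified outside $T$ and ramified at every prime dividing~$\fq$;
\item for each $v\in T$, the restrictions of the members to $G_{F_v}$ are all conjugate.
\end{enumerate}
For $r\in\cR$ and $\fp\notin T$, let $z$ be the ratio of the eigenvalues of $r(\Frob_\fp)$ and put
\[ x_r(\fp^j)=\sum_{m=-j}^{j}z^m.\]
We extend $x_r$ multiplicatively to all integral ideals prime to~$30\fq$. This section is devoted to the following inequality.

\begin{proposition}\label{prop:sieve}
Let $\cR$ be a family of level~$\fq$. Let $\beta_\fa$ be complex numbers, indexed by the integral ideals $\fa$ prime to $30\fq$ of norm at most~$M$. Then
\[ \sum_{r\in\cR}\Big|\sum_\fa\beta_\fa x_r(\fa)\Big|^2\ll (DqM)^\eps D^{1/2}\Big(Dq\sum_\fa|\beta_\fa|^2+M\Big(\sum_\fa|\beta_\fa|\Big)^2\Big).\]
\end{proposition}

\subsection{The Poincar\'e series}

Write $\AAA=\AAA_F$. Let $\fd$ be the different of~$F$ and $\psi_F$ the standard character of $F\backslash\AAA$. Choose a finite id\`ele $a$ generating $\fd\fq$ and put $\psi(x)=\psi_F(x/a)$. The largest fractional ideal on which $\psi_v$ is trivial is $\fp_v$ for $v\mid\fq$, and it is $\cO_v$ at the other finite places. We can choose $a$ so that, for $v\in S$, the pair $(F_v,\psi_v)$ belongs to a finite list depending only on~$n$. Let
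\[ \alpha=\diag(a,1),\qquad \Gamma=\alpha\,\SL_2(F)\,\alpha^{-1},\qquad \Gamma_\infty=\{n(x)\;|\;x\in aF\}.\]
We use the products of the local measures of \S\ref{sec:local}. Since $F\backslash\AAA$ has volume $\asymp D^{1/2}$ and $\SL_2$ has Tamagawa number one, we have
\begin{equation}\label{eq:vol}
V:=\mathrm{vol}(aF\backslash\AAA)\asymp D^{-1/2}q^{-1},\qquad \mathrm{vol}(\Gamma\backslash\SL_2(\AAA))\asymp D^{3/2}.
\end{equation}

For each $r\in\cR$ choose a lift, and let $\pi$ be the corresponding cuspidal representation. For $v\in T$, condition~(ii) shows that $\pi_v$ is a twist, by a character of finite order, of a representation $\pi_v^0$ that does not depend on~$r$. We choose $\pi_v^0$, a Whittaker function $W_v$ of it and a function $f_v\in\cC(\psi_v)$ as follows.

For $v\mid\fq$, we take them from Proposition~\ref{prop:ram}. For $v\in S$, there are only $O(1)$ possibilities for $(F_v,\psi_v,r|_{G_{F_v}})$. For each of them we fix $\pi_v^0$, $W_v$ and $f_v$ with $(W_v,f_v)=1$. The constants in Lemma~\ref{lem:trivial} are then $O(1)$.

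For $v\notin T$, the representation $\pi_v$ has an unramified twist $\pi_v^0$ by a character of finite order. We let $W_v$ be its normalised spherical Whittaker function.

For an integral ideal $\fa$ prime to $30\fq$, let $f_\fa$ be the product of the $f_v$ for $v\in T$ and of the functions $f_{\mathrm{ord}_v(\fa)}$ of Lemma~\ref{lem:unram} for $v\notin T$. Define
\[ P_\fa(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}f_\fa(\gamma g).\]
The sum is locally finite, and $P_\fa$ has compact support on $\Gamma\backslash\SL_2(\AAA)$.

\begin{lemma}\label{lem:geom}
If $\fa$ and $\fb$ have norm at most~$M$, then
\[ \langle P_\fa,P_\fb\rangle\ll (qM)^\eps\big(\delta_{\fa=\fb}\,D^{-1/2}q^{-1}+MD^{-3/2}q^{-2}\big).\]
\end{lemma}

\begin{proof}
We unfold $P_\fb$ and use the Bruhat decomposition. The element $\diag(t,t^{-1})$ contributes only if $t^2=1$, as one sees by integrating over $aF\backslash\AAA$. Thus
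\[ \langle P_\fa,P_\fb\rangle=V\sum_\pm\big(f_\fa(\pm\,\cdot\,),f_\fb\big)+\sum_{c\in F^\times}\prod_v I(c/a_v;f_{\fa,v},f_{\fb,v}).\]
By Lemma~\ref{lem:unram}(a) and Proposition~\ref{prop:ram}(b), the first term vanishes for $\fa\neq\fb$ and is $O(Vq^\eps)$ for $\fa=\fb$.

For $c\in F^\times$, write
\[ c\,\fa\fb\,(\fd\fq)^{-1}=\fc_0\fc_1,\]
where $\fc_0$ is supported above $30$ and $\fc_1$ is prime to~$30$. Suppose that the term of $c$ is non-zero. By \S\ref{sec:local}, the ideal $\fc_1$ is integral, $\fc_0$ has bounded denominator, and $|c|_v\ll1$ at all infinite places. Since
\[ |\Nm c|=\frac{Dq\,\Nm\fc_0\,\Nm\fc_1}{\Nm(\fa\fb)},\]
it follows that $\Nm\fc_1\ll M^2/(Dq\,\Nm\fc_0)$ and $|\Nm c|\gg M^{-2}$. We multiply the bounds of Lemma~\ref{lem:trivial}, Lemma~\ref{lem:unram}(c) and Proposition~\ref{prop:ram}(c). The term of $c$ is then
\[ \ll (qM)^\eps\cdot\frac{\Nm\fc_0}{|\Nm c|}\cdot\frac{(\Nm\fc_1)^{1/2}\,\Nm(\fc_1+\fa^2)^{1/2}}{q^{1/2}\,\Nm(\fa\fb)}
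=\frac{(qM)^\eps}{Dq^{3/2}}\cdot\frac{\Nm(\fc_1+\fa^2)^{1/2}}{(\Nm\fc_1)^{1/2}}.\]

A pair $(\fc_0,\fc_1)$ determines $c$ up to a unit, and all the numbers $\log|c|_v$ with $v$ infinite are $O(\log 2M)$. Only $O(1)$ algebraic integers of degree at most $n$ have all their conjugates bounded by~$2$. So each pair comes from $O((\log 2M)^n)$ values of~$c$.

There are $O(m^\eps)$ integral ideals of norm~$m$, uniformly in~$F$. Sorting by the divisor $\fc_1+\fa^2$ of~$\fa^2$, we get
\[ \sum_{\Nm\fc_1\le Y}\frac{\Nm(\fc_1+\fa^2)^{1/2}}{(\Nm\fc_1)^{1/2}}\ll M^\eps Y^{1/2}\qquad(Y\ll M^2).\]
Finally, $\sum_{\fc_0}(\Nm\fc_0)^{-1/2}\ll1$, being a product of $O(1)$ geometric series. Altogether the sum over $c$ is $\ll(qM)^\eps D^{-1}q^{-3/2}\cdot M(Dq)^{-1/2}$, as claimed.
\end{proof}

\subsection{Restriction of cusp forms to $\SL_2$}

Let $r\in\cR$, with $\pi$ and the $W_v$ as above. Write $\pi_v=\pi_v^0\otimes\mu_v$, with $\mu_v=1$ for almost all~$v$. There is a unique $\varphi\in\pi$ whose $\psi_F$-Whittaker function $W_\varphi$, taken with respect to the probability measure on $F\backslash\AAA$, satisfies
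\[ W_\varphi(\alpha^{-1}g)=\prod_v W_v(g_v)\,\mu_v(\det g_v).\]
For $g\in\SL_2(\AAA)$ put $\varphi_r(g)=\varphi(\alpha^{-1}g)$. This function is left invariant under~$\Gamma$, and its $\psi$-Whittaker function is $\prod_vW_v$.

\begin{lemma}\label{lem:spec}
The functions $\varphi_r$, for $r\in\cR$, are pairwise orthogonal in $L^2(\Gamma\backslash\SL_2(\AAA))$. They satisfy
\[ \|\varphi_r\|^2\ll (Dq)^\eps Dq^{-1}\qquad\text{and}\qquad \langle\varphi_r,P_\fa\rangle=\lambda\,x_r(\fa),\]
where $\lambda\gg D^{-1/2}q^{-3/2-\eps}$ is independent of $r$ and~$\fa$.
\end{lemma}

\begin{proof}
Unfolding gives $\langle\varphi_r,P_\fa\rangle=V\prod_v(W_v,f_{\fa,v})$. The last assertion therefore follows from \eqref{eq:vol}, Lemma~\ref{lem:unram}(b) and Proposition~\ref{prop:ram}(b).

For $\fp\notin T$, the function $\varphi_r$ is an eigenfunction of the spherical Hecke algebra of $\SL_2(F_\fp)$, with Satake parameter $r(\Frob_\fp)$. If $\varphi_r$ and $\varphi_{r'}$ are not orthogonal, then $\Ad r\cong\Ad r'$ by Chebotarev's theorem. Isomorphic orthogonal representations are conjugate under $\mathrm{O}_3(\CC)=\PGL_2(\CC)\times\{\pm1\}$, and so $r=r'$.

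It remains to bound the norm. Denote by $m(\varphi)$ the mean value of $|\varphi|^2$ on $\AAA^\times\GL_2(F)\backslash\GL_2(\AAA)$. For $h\in\GL_2(\AAA)$, consider the mean value of $g\mapsto|\varphi(gh)|^2$ on $\SL_2(F)\backslash\SL_2(\AAA)$. It is a continuous function of the class of $\det h$ in the compact group $F^\times\backslash\AAA^\times/(\AAA^\times)^2$. Its Fourier coefficient at a quadratic character $\eta\neq1$ is the inner product of $\varphi\otimes\eta$ and~$\varphi$. This vanishes, because $\Ad r$ is irreducible and hence $\pi\otimes\eta\not\cong\pi$. The function is thus constant, equal to $m(\varphi)$. Taking $h=\alpha^{-1}$ and using \eqref{eq:vol}, we obtain $\|\varphi_r\|^2\asymp D^{3/2}m(\varphi)$.

With our measures, the Rankin--Selberg formula (\cite[Proposition~6]{Wal}, see also \cite[Proposition~2.1]{CST}) reads
\[ m(\varphi)\asymp D^{-1/2}\,\frac{L^T(1,\Ad r)}{\zeta_F^T(2)}\prod_{v\in T}\int_{F_v^\times}|W_v(\diag(y,1))|^2\,\frac{dy}{|y|}.\]
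The factor $D^{-1/2}$ arises because the measure that is self-dual for $\psi_F$ gives $\cO_v$ the volume $(\Nm\fd_v)^{-1/2}$. The product over $T$ is $O(q^{-1})$ by Proposition~\ref{prop:ram}(a). The function $L(s,\Ad r)$ is entire by Gelbart and Jacquet~\cite{GJ}. As an Artin $L$-function over~$\QQ$, it has degree $3n$ and conductor $O(D^3q^3)$. The convexity bound therefore gives $L^T(1,\Ad r)\ll(Dq)^\eps$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sieve}.]
We apply Bessel's inequality to $P=\sum_\fa\overline{\beta_\fa}P_\fa$ and the orthogonal system $(\varphi_r)_{r\in\cR}$. By Lemma~\ref{lem:spec}, this yields
\[ \sum_{r\in\cR}\Big|\sum_\fa\beta_\fa x_r(\fa)\Big|^2\le\lambda^{-2}\sup_r\|\varphi_r\|^2\cdot\|P\|^2\ll(Dq)^\eps D^2q^2\,\|P\|^2.\]
Expanding $\|P\|^2$ and inserting Lemma~\ref{lem:geom} gives the result.
\end{proof}

\section{Counting via amplification}

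\subsection{Exotic representations}

The following relations are of the kind introduced by Duke~\cite{Duke}.

\begin{lemma}\label{lem:rel}
Let $r$ be exotic and unramified at~$\fp$. If $r$ has image~$A_5$, then $x_r(\fp^6)-x_r(\fp^4)-x_r(\fp)=1$. Otherwise, $x_r(\fp^4)-x_r(\fp^2)-x_r(\fp)=1$.
\end{lemma}

\begin{proof}
The order of $r(\Frob_\fp)$ is $1$, $2$, $3$ or $5$ in the first case, and $1$, $2$, $3$ or $4$ in the second. The claim can be read off from Table~\ref{table:x}, in which $u=(1\pm\sqrt5)/2$.
\end{proof}

\begin{table}[ht]
\begin{center}
\begin{tabular}{||c|c|c|c|c||}
\hline
Order of $r(\Frob_\fp)$ & $x_r(\fp)$ & $x_r(\fp^2)$ & $x_r(\fp^4)$ & $x_r(\fp^6)$\\
\hline
$1$ & $3$ & $5$ & $9$ & $13$\\
$2$ & $-1$ & $1$ & $1$ & $1$\\
$3$ & $0$ & $-1$ & $0$ & $1$\\
$4$ & $1$ & $-1$ & $1$ & $-1$\\
$5$ & $u$ & $0$ & $-1$ & $u$\\
\hline
\end{tabular}
\end{center}
\caption{Values of $x_r$}\label{table:x}
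\end{table}

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
We sort the representations counted by $e(F,\fq)$ according to their image and to their restrictions to $G_{F_v}$, for $v\in S$ and for $v\mid\fq$. There are $O(1)$ possibilities at each $v\in S$. The same holds at the other places dividing~$\fq$, since there the restriction factors through the tame Galois group, which has two topological generators. We obtain $O(q^\eps)$ families, whose levels divide~$\fq$. The claimed bounds increase with~$q$. It is therefore enough to prove them for a single family $\cR$ of level~$\fq$ whose members have isomorphic images.

Let $\cP$ be a set of $L\ge1$ primes of~$F$, of norm at most $Y$ and not dividing~$30\fq$. We sum the relation of Lemma~\ref{lem:rel} over $\fp\in\cP$. This gives coefficients $\beta_\fa\in\{0,\pm1\}$, supported on $3L$ ideals of norm at most~$Y^6$, with $\sum_\fa\beta_\fa x_r(\fa)=L$ for all $r\in\cR$. By Proposition~\ref{prop:sieve},
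\begin{equation}\label{eq:final}
\#\cR\ll(DqY)^\eps D^{1/2}\Big(\frac{Dq}{L}+Y^6\Big).
\end{equation}

For \eqref{main:a}, take $Y=Cq^{1/7}$ with $C$ large in terms of~$F$. Only $O(\log 2q)$ primes divide $30\fq$, so the prime ideal theorem allows $L\gg_FY/\log Y$. Then \eqref{eq:final} gives $\#\cR\ll_Fq^{6/7+\eps}$.

For \eqref{main:b}, let $Z=C(Dq)^{1/(6n+1)}$ with $C$ large in terms of~$n$. Choose one prime of $F$ above each rational prime $p\le Z$ not dividing~$30q$. We may then take $Y=Z^n$ and $L\gg Z/\log Z$, and \eqref{eq:final} gives the result.
\end{proof}

\subsection{Modular forms}

\begin{proof}[Proof of Corollary~\ref{cor:dim}.]
Each newform of level dividing $N$ contributes $O(N^\eps)$ to the dimension. By~\cite{DS}, it is determined by an Artin representation $\rho$ of determinant~$\chi$ whose conductor divides~$N$.

Suppose that $\rho$ is exotic. Its projectivisation is automorphic and unramified at the primes not dividing~$N$. By Theorem~\ref{thm:main}, there are $O(\mathrm{rad}(N)^{6/7+\eps})$ possibilities for it. Two such $\rho$ with the same projectivisation differ by a character of order at most two that is unramified outside~$N$. There are $O(N^\eps)$ such characters.

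The dihedral case is well known, but we include the argument. Here $\rho$ is induced from a finite order Hecke character $\xi$ of a quadratic field~$E$. Its conductor $\mathfrak f$ satisfies $|d_E|\,\Nm\mathfrak f\mid N$, which leaves $O(N^\eps)$ pairs $(E,\mathfrak f)$. The restriction of $\xi$ to $\AAA_\QQ^\times$ is determined by $\chi$ and~$E$. For a given pair, the quotient of two admissible characters is therefore a character of the narrow class group of the order $\ZZ+\mathfrak f$. If $m$ is the least positive integer in~$\mathfrak f$, this order has index $\Nm\mathfrak f/m\le(\Nm\mathfrak f)^{1/2}$ in the maximal order. So its discriminant is at most $N$ in absolute value, and its narrow class number is $O(N^{1/2+\eps})$.
\end{proof}

\subsection{Number fields}

To pass from fields to automorphic forms we use the following theorem. For $F=\QQ$ it is a consequence of~\cite{KW,Kisin}.

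\begin{theorem}[{\cite[Th\'eor\`eme~0.3]{PS}}]\label{thm:PS}
Let $F$ be totally real, and let $\rho:G_F\to\GL_2(\CC)$ be continuous and irreducible. If every complex conjugation has determinant $-1$ under~$\rho$, then $\rho$ is attached to a Hilbert cusp form of parallel weight one.
\end{theorem}

\begin{proof}[Proof of Corollaries~\ref{cor:fields} and~\ref{cor:unram}.]
Let $F$ be totally real and let $E/F$ be a totally imaginary $A_5$-extension. An embedding of $A_5$ in $\PGL_2(\CC)$ gives an exotic representation~$r$, which determines~$E$. Under any lift of~$r$, a complex conjugation maps to a non-scalar involution, and this has determinant~$-1$. Hence $r$ is automorphic by Theorem~\ref{thm:PS}. Corollary~\ref{cor:unram} is now the case $\fq=(1)$ of Theorem~\ref{thm:main}~\eqref{main:b}.

The quintic extensions of $F$ inside $E$ are all conjugate. Let $\Delta$ be the norm of their relative discriminant, and let $\fq$ be the product of the ramified primes. At a ramified prime not dividing~$30$, the inertia group is tame and generated by a non-trivial even permutation of five letters. Such a permutation has at most three cycles, so the prime divides the discriminant at least twice. It follows that $q\ll\Delta^{1/2}$.

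A given $\Delta$ allows $O(\Delta^\eps)$ ideals~$\fq$, and so Theorem~\ref{thm:main}~\eqref{main:a} leaves $O_F(\Delta^{3/7+\eps})$ fields. For $\Delta\le X$, the number of fields is
\[ \ll_F\sum_{\Nm\fq\ll X^{1/2}}(\Nm\fq)^{6/7+\eps}\ll_F X^{13/14+\eps}.\]
For $F=\QQ$, the Galois closure of a field that is not totally real is totally imaginary. This gives the first part of Corollary~\ref{cor:fields}.
\end{proof}

\end{document}
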